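\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Graph}{graph}

\title{Stable mean curvature flows have only cylindrical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

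\begin{document}

\begin{abstract}
We prove that the mean curvature flow of a closed embedded hypersurface in $\RR^{n+1}$ depends Lipschitz continuously on its initial condition if and only if all of its singularities are multiplicity-one spheres and cylinders. Nothing is assumed about the dimension, the entropy, the blow-up rate, or the multiplicity and regularity of tangent flows. The main ingredient is that every other singular point is a critical point of the level set function. This also gives two cases of Huisken's genericity conjecture in every dimension: at the extinction time of closed hypersurfaces, and at the first singular time of periodic tubes with reflection symmetries.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of results}

Hypersurfaces $M(t)\subset\RR^{n+1}$ move by mean curvature flow if their normal velocity equals their mean curvature vector. The simplest singularities of this flow are modeled on the shrinkers
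\[
\SS^{j}(\sqrt{2j})\times\RR^{n-j},\qquad 1\le j\le n.
\]
We call all of these, and their rotations, \emph{cylinders}, so that the sphere is included. A singular point is \emph{cylindrical} if its tangent flows are shrinking cylinders of multiplicity one. Huisken conjectured that a generic flow has no other singularities \cite[\#8]{IlmanenProblems}.

The conjecture rests on the belief that every other singularity is unstable. So far this has been established by studying the tangent flow, which must first be known to have multiplicity one and a small singular set. When $n\ge 3$, neither property is known for an arbitrary flow. In this paper we prove instability without any such information. Informally:
\begin{quote}
\emph{In every dimension, a mean curvature flow is Lipschitz stable under perturbations of its initial condition exactly when all of its singularities are cylindrical.}
\end{quote}
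In particular, multiplicity one is a consequence of stability. We then use the same analysis to perturb singularities away:
\begin{quote}
\emph{In every dimension, the flow of a generic closed hypersurface has only cylindrical singularities at its extinction time. The flow of a generic symmetric tube has only cylindrical singularities at its first singular time.}
\end{quote}
Precise statements are in Section \ref{sec:statements}. We do not prove Huisken's conjecture in full, and Section \ref{sec:missing} explains what is missing.

\subsection{Stability and generic singularities}

Colding--Minicozzi \cite{CM} proved that cylinders are the only smooth non-flat shrinkers that are entropy stable. The underlying spectral fact is that, on any other shrinker, a positive variation grows faster than the variation $H$ that comes from translating in time. Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS} converted this into a statement about initial data. They flow a whole foliation at once, and they classify the ancient flows on one side of a compact or asymptotically conical shrinker. Together with \cite{CCS} and the multiplicity-one theorem of Bamler--Kleiner \cite{BK}, this proves Huisken's conjecture in $\RR^3$. Chodosh--Mantoulidis--Schulze \cite{CMS} treat $\RR^4$ and $\RR^5$ when the entropy is at most $2$, or under a strong form of the multiplicity-one conjecture. Their argument needs an extra spectral hypothesis for tangent flows that split off $\RR^3$.

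Flows with only cylindrical singularities are now well understood. Bamler--Lai \cite{BL} showed that such singularities have mean convex neighborhoods, so the flow is unique by Hershkovits--White \cite{HW}. Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS} showed that a further perturbation of the initial condition leaves only finitely many singular points. Our results go in the opposite direction, from a property of the evolution to the cylindrical structure.

\subsection{Our statements}\label{sec:statements}

Write $\cM(M)\subset\RR^{n+1}\times[0,\infty)$ for the level set flow of a closed embedded hypersurface $M$. We say that $M$ is \emph{Lipschitz stable} if there is a constant $C$ so that
\begin{equation}\label{eq:stable}
d_{\cH}\big(\cM(\Graph_M\varphi),\cM(M)\big)\le C\sup_M|\varphi|
\end{equation}
for all smooth $\varphi$ with $\sup|\varphi|$ small. Here $d_\cH$ is the Hausdorff distance for the \emph{Euclidean} metric on spacetime.

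\begin{theorem}\label{theo:stable}
Let $M^n\subset\RR^{n+1}$ be a closed connected embedded hypersurface. The following are equivalent.
\begin{enumerate}
\item[(a)] Some unit-regular cyclic integral Brakke flow starting at $M$ has only cylindrical singularities.
\item[(b)] $M$ is Lipschitz stable.
\end{enumerate}
\end{theorem}

The new implication is (b)$\Rightarrow$(a). The other one follows from \cite{BL} by a barrier argument of the kind used in \cite{HW,Szekelyhidi}. Thus Huisken's conjecture is equivalent to the density of Lipschitz stable initial data.

There is also a linear version. A \emph{Jacobi field} on a smooth flow is a solution of the linearized equation $(\partial_t-\Delta)w=|A|^2w$. The Jacobi fields generated by translations of spacetime are $O(1+|H|)$. The next result says that, at a non-cylindrical singularity, every positive Jacobi field outgrows them. It extends the spectral fact of \cite{CM} from smooth shrinkers to arbitrary singular points at the first singular time.

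\begin{theorem}\label{theo:linear}
Let $M(t)$, $t\in[0,T)$, be a smooth flow of closed embedded hypersurfaces in $\RR^{n+1}$, and let $w$ be a positive Jacobi field on it. If $X=(x_0,T)$ is a singular point that is not cylindrical, then
\[
\frac{1+|H|}{w}(Y)\to0\quad\text{as $Y\to X$ along the flow.}
\]
\end{theorem}

To go past the first singular time, we follow \cite{CCMS} and place $M$ in a foliation $\{M_s\}$. Let $u$ be the associated solution of the level set equation, so that $\cM(M_s)=\{u=s\}$ for $|s|<1$; see Section \ref{sec:levelset}. The function $u$ is Lipschitz on spacetime. Using Euclidean balls of spacetime, set
\[
\lip u(X):=\lim_{r\to0}\Lip\big(u|_{B_r(X)}\big).
\]
Call $s$ \emph{exceptional} if it is the value of $u$ at a local maximum or minimum (not necessarily strict) in $\{t>0\}$. An exceptional value is the maximum or minimum of $u$ on some closed rational ball, so there are only countably many.

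\begin{theorem}\label{theo:critical}
Suppose that $s\in(-1,1)$ is not exceptional. If $X\in\cM(M_s)\cap\{t>0\}$ is neither a regular point nor a cylindrical singular point, then $\lip u(X)=0$.
\end{theorem}

Our two genericity results follow from this.

\begin{theorem}\label{theo:extinction}
Let $\{M_s\}$ be a foliation by closed connected hypersurfaces in $\RR^{n+1}$. For almost every $s$, every point of $\cM(M_s)$ at its extinction time is a cylindrical singular point.
\end{theorem}

For the second, write points of $\RR^{n+1}$ as $(y,z)\in\RR^k\times\RR^l$, where $k\geq 1$ and $l\ge2$. A \emph{symmetric tube} is a connected properly embedded hypersurface $M$ such that:
\begin{itemize}
\item $M$ is $\ZZ^k$-periodic in $y$, is bounded in $z$, and does not meet $\{z=0\}$;
\item $M$ is invariant under each reflection $z_i\mapsto-z_i$;
\item for some $c>0$ and each $i$, the outward normal satisfies $\nu\cdot\partial_{z_i}\ge cz_i$ on $M\cap\{z_i\ge0\}$.
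\end{itemize}
These conditions are $C^2$-open among periodic hypersurfaces with the given reflection symmetries. Every periodic hypersurface $\{|z|=U(y)\}$ with $U>0$ is a symmetric tube. Vel\'azquez's Type II solutions \cite{Velazquez}, whose tangent flow is a Simons cone, are locally of this form. So are their products with Euclidean factors of any dimension.

\begin{theorem}\label{theo:tubes}
Let $\{M_s\}$ be a foliation by symmetric tubes. For almost every $s$, all singularities of the flow of $M_s$ at its first singular time are cylindrical.
\end{theorem}

\subsection{Our method: noncollapsing relative to a Jacobi field}

Let $1/Z(x)$ be the largest radius for which the two balls tangent to the hypersurface at $x$ avoid it. Andrews \cite{Andrews} bounded $Z/H$ for mean convex flows, and Andrews--Langford--McCoy \cite{ALM} observed that the reason is that $Z$ is a subsolution of the linearized equation. Brendle \cite{Brendle} found an additional gradient term in this inequality, and Brendle--Naff \cite{BN} localized the bound for $Z/H$. The gradient term implies that
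\[
(\partial_t-\Delta)\log(Z/v)\le0
\]
for \emph{every} positive Jacobi field $v$. No curvature appears on the right, so Huisken's monotonicity formula applies to this quantity.

The new point is the choice of $v$. Suppose that $m=\limsup H/w$ is positive at $X$. Then $v=(m+2\delta)w-H$ is a positive Jacobi field near $X$, and $Z/v$ is large only where $H$ is comparable to $w$. At such points $Z\le CH$. Monotonicity shows that these mean convex, noncollapsed points occupy a definite portion of the flow at every small scale. This produces a piece of the tangent flow with multiplicity one and $H\ge0$. The dissipation term in the monotonicity formula then spreads that piece over the whole tangent flow.

To reach weak flows, we run this argument on the smooth graphs in $\RR^{n+2}$ by which Evans--Spruck \cite{ES} approximate the level set flow. Haslhofer--Kleiner \cite{HK} used a similar device to extend Andrews' estimate past singularities.

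\subsection{What is not proved}\label{sec:missing}

By Theorem \ref{theo:critical}, Huisken's conjecture would follow in all dimensions if the critical values of $u$ had measure zero. We have not been able to prove this, and $u$ is far less regular than Sard's theorem requires. Theorems \ref{theo:extinction} and \ref{theo:tubes} concern singularities for which Sard's theorem for Lipschitz functions of one variable is enough. This is why the dimension of the Euclidean factor of a tangent flow plays no role in them.

\subsection{Organization of the paper}

Section \ref{sec:prelim} fixes conventions. Section \ref{sec:subsolutions} constructs subsolutions of the heat equation, and Section \ref{sec:criterion} uses them to recognize cylinders and to prove Theorem \ref{theo:linear}. Theorems \ref{theo:critical} and \ref{theo:stable} are proved in Sections \ref{sec:critical} and \ref{sec:stable}, and the genericity results in Section \ref{sec:generic}. Appendix \ref{app:twopoint} contains the two-point computation.

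\section{Preliminaries}\label{sec:prelim}

\subsection{Smooth flows}

A \emph{smooth flow} $\cN$ is a smooth family of properly embedded hypersurfaces $N(t)\subset\RR^{d+1}$ without boundary, with unit normal $\nu$, that moves by $\partial_tx=H\nu$. Here $A(\xi,\zeta)=-D_\xi\nu\cdot\zeta$ and $H=\operatorname{tr}A$. We will use both $d=n$ and $d=n+1$. We identify a flow with its spacetime track, write $\ft$ for the time coordinate, and set $\Box=\partial_t-\Delta$.

The coordinate functions satisfy $\Box x_i=0$, while $H$ and the components of $\nu$ are Jacobi fields. A positive Jacobi field $v$ satisfies
\begin{equation}\label{eq:logv}
\Box\log v=|A|^2+|\nabla\log v|^2 .
\end{equation}
We say that $\cN$ has \emph{area ratios at most $\Lambda$} if $\cH^d(N(t)\cap B_r(x))\le\Lambda r^d$ for all $x,r,t$. By Huisken's monotonicity formula \cite{Huisken}, such a bound at the initial time gives one at all later times. For $Y=(y,t_Y)$ and $t<t_Y$, set
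\[
\rho_Y(x,t)=(4\pi(t_Y-t))^{-d/2}\exp\Big(-\frac{|x-y|^2}{4(t_Y-t)}\Big).
\]

\subsection{Brakke flows and shrinkers}

We use the terminology of \cite[Section 2]{CCMS}, and the following known facts.
\begin{enumerate}
\item[(B1)] Smooth flows with uniformly bounded area ratios subconverge to a unit-regular integral Brakke flow. Away from the initial time the supports converge as well \cite{IlmanenElliptic,White}.
\item[(B2)] Suppose that unit-regular flows converge to a flow that is smooth with multiplicity one near some point. Then they are eventually smooth, and converge smoothly, near that point \cite{White}.
\item[(B3)] For $t<0$, a tangent flow moves by dilations, and its slices are integral varifolds with $\bH=x^\perp/(2t)$. We call such varifolds \emph{shrinkers}.
\item[(B4)] Two nonzero shrinkers (for the same $t$) have intersecting supports \cite[Appendix D]{CCMS}.
\item[(B5)] A smooth complete embedded shrinker with polynomial area growth and $H\ge0$ is a hyperplane or a cylinder \cite[Theorem 0.17]{CM}.
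\end{enumerate}

\subsection{Foliations and level set flows}\label{sec:levelset}

Let $M$ be either a closed connected embedded hypersurface or a symmetric tube. A \emph{foliation} is a smooth embedding of $M\times[-2,2]$ in $\RR^{n+1}$, periodic if $M$ is. We write $M_s$ for the image of $M\times\{s\}$, with $s$ increasing outward. All of our statements are local in $s$, so we only consider $|s|<1$.

Fix a smooth nondecreasing function $\theta$ on $[-2,2]$ that is constant near each endpoint and has $\theta(s)=s$ for $|s|\le1$. Set $u_0=\theta(s)$ on $M_s$, and extend $u_0$ by constants to $\RR^{n+1}$. Let $u$ be the viscosity solution of
\begin{equation}\label{eq:levelset}
u_t=\Big(\delta_{ij}-\frac{u_iu_j}{|Du|^2}\Big)u_{ij},\qquad u(\cdot,0)=u_0 .
\end{equation}
Call a closed subset of spacetime a \emph{set subsolution} if its indicator function is a viscosity subsolution of this equation. This is a local condition. We recall the following from \cite{ES,CGG,Giga}.
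\begin{enumerate}
\item[(L1)] $\{u=s\}=\cM(M_s)$. This set agrees with the smooth flow of $M_s$ as long as the latter exists.
\item[(L2)] $\{u\ge a\}$ is a set subsolution. It contains every set subsolution whose initial slice lies in $\{u_0\ge a\}$. The same holds with $\le$ in place of $\ge$.
\item[(L3)] For $\eps\in(0,1]$, the equation
\[
u^\eps_t=\Big(\delta_{ij}-\frac{u^\eps_iu^\eps_j}{\eps^2+|Du^\eps|^2}\Big)u^\eps_{ij},\qquad u^\eps(\cdot,0)=u_0,
\]
has a smooth bounded solution whose derivatives are bounded on bounded time intervals. Moreover $|Du^\eps|\le\sup|Du_0|$, and $u^\eps\to u$ locally uniformly as $\eps\to0$.
\end{enumerate}

A point $X\in\{u=s\}$ is \emph{regular} if $\{u=s\}$ is a smooth mean curvature flow in a spacetime neighborhood of $X$. It is a \emph{cylindrical singular point} if every sequence of parabolic blow-ups of $\{u=s\}$ about $X$ has a subsequence that converges to a shrinking cylinder, smoothly and with one sheet, on compact subsets of $\{t<0\}$.

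\section{Subsolutions of the heat equation}\label{sec:subsolutions}

On a smooth flow, define
\[
Z(x,t)=\sup_{y\in N(t)\setminus\{x\}}\frac{2|(y-x)\cdot\nu(x,t)|}{|y-x|^2}.
\]
Letting $y\to x$ shows that the principal curvatures satisfy $|\kappa_i|\le Z$, so $|H|\le dZ$. The quotient is at most $2/|y-x|$. Without the absolute value, it extends smoothly to $y=x$ when $y$ is written in polar coordinates about $x$. Hence $Z$ is continuous. Moreover, near a point where $Z>0$, it is the supremum of a family of functions of $(x,t)$ that is bounded in $C^2$. So $Z$ is locally Lipschitz and semiconvex on $\{Z>0\}$.

By a \emph{subsolution} we mean a locally Lipschitz function $f$ with $\Box f\le0$ in the sense of distributions.

\begin{lemma}\label{lemm:subsolution}
Let $v$ be a positive Jacobi field on an open subset of a smooth flow, and let $a>0$. Then
\[
\big(\log(a/v)\big)_+\qquad\text{and}\qquad\big(\log(aZ/v)\big)_+
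\]
are subsolutions on that subset.
\end{lemma}

\begin{proof}
The positive part of a subsolution is a subsolution, so the first claim follows from \eqref{eq:logv}. The second function vanishes near $\{Z=0\}$. On $\{Z>0\}$, Lemma \ref{lemm:twopoint} shows that $\Box\log Z\le|A|^2$ wherever $Z$ is twice differentiable. A semiconvex function is twice differentiable almost everywhere, and the singular part of its Laplacian is nonnegative. So the inequality holds in the sense of distributions. Now subtract \eqref{eq:logv}.
\end{proof}

We will use the following localized form of Huisken's monotonicity formula. Given $x_0$ and $R$, let $\eta$ be a standard cutoff function that is supported in $B_{2R}(x_0)$ and equals $1$ on $B_R(x_0)$.

\begin{lemma}\label{lemm:meanvalue}
Let $\cN$ be a smooth flow with area ratios at most $\Lambda$. Let $0\le f\le\Lambda$ be a subsolution on $\cN\cap(B_{2R}(x_0)\times[t_1,t_2])$. If $Y=(y,t_Y)$ has $|y-x_0|\le R/2$ and $t_Y>t_2$, then
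\begin{equation}\label{eq:monotonicity}
\int_{N(t_2)}f^2\eta^2\rho_Y+2\int_{t_1}^{t_2}\!\!\int_{N(t)}|\nabla f|^2\eta^2\rho_Y
\le\int_{N(t_1)}f^2\eta^2\rho_Y+C\,\frac{t_2-t_1}{R^2},
\end{equation}
where $C=C(d,\Lambda)$. If instead $t_Y=t_2$ and $Y\in\cN$, then $f(Y)^2$ is at most the right hand side.
\end{lemma}

\begin{proof}
We have $\Box f^2\le-2|\nabla f|^2$ weakly. Testing with $g=\eta^2\rho_Y$ gives
\begin{align*}
\frac{d}{dt}\int f^2g+2\int|\nabla f|^2g
&\le\int f^2\big(\partial_tg+\Div_{N(t)}Dg+2\bH\cdot Dg-|\bH|^2g\big)\\
&\le\int f^2\Big(\partial_tg+\Div_{N(t)}Dg+\frac{|D^\perp g|^2}{g}\Big).
\end{align*}
The last bracket vanishes where $\eta\equiv1$, by Huisken's identity for $\rho_Y$. On $B_{2R}(x_0)\setminus B_R(x_0)$ we have $|x-y|\ge R/2$, so it is at most $CR^{-d-2}$ there. This proves \eqref{eq:monotonicity}. For the last claim, let the upper time tend to $t_Y$.
\end{proof}

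\begin{corollary}\label{coro:noncollapsing}
Let $\cN$ be a smooth flow on $[0,T]$ with bounded area ratios. Let $w$ be a positive Jacobi field such that $Z/w$ is bounded. If $Z\le Lw$ at $t=0$, then $Z\le Lw$ at all times.
\end{corollary}

\begin{proof}
Apply the last claim of Lemma \ref{lemm:meanvalue} to $f=(\log(Z/Lw))_+$, and let $R\to\infty$.
\end{proof}

\section{A criterion for cylindrical tangent flows}\label{sec:criterion}

The following lemma is our source of multiplicity one. It only requires tangent balls at a single point.

\begin{lemma}\label{lemm:density}
Let $V$ be an integral $d$-varifold in $\RR^{d+1}$ with mass measure $\mu$ and generalized mean curvature $\bH$. Suppose that $V$ has density one at $p$. Suppose also that, for some unit vector $e$,
\[
|(y-p)\cdot e|\le K|y-p|^2\ \text{ on }\supp V,\qquad
\int_{B_r(p)}(1+|\bH|^2)\,d\mu\le Kr^d\ \text{ for }r\le2 .
\]
Then $|\mu(B_r(p))-\omega_dr^d|\le C(d,K)\,r^{d+1}$ for $r\le1$.
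\end{lemma}

\begin{proof}
Take $p=0$. Let $\zeta$ be a standard cutoff function for $B_r\subset B_{2r}$. The first variation formula for $\zeta^2(y\cdot e)e$ and the Cauchy--Schwarz inequality give
\[
\int\zeta^2|e^T|^2\,d\mu\le C\int\Big((y\cdot e)^2|D\zeta|^2+\zeta^2|y\cdot e||\bH|\Big)d\mu\le Cr^{d+2}.
\]
Since $|y^\perp|\le|y\cdot e|+|y||e^T|$, we get $\int_{B_r}|y^\perp|^2d\mu\le Cr^{d+4}$ for all $r\le1$. The monotonicity identity \cite[\S17]{Simon} reads
\[
\frac{\mu(B_r)}{r^d}-\omega_d=\int_{B_r}\frac{|y^\perp|^2}{|y|^{d+2}}\,d\mu+\int_0^r\sigma^{-d-1}\int_{B_\sigma}y\cdot\bH\,d\mu\,d\sigma .
\]
Summing over dyadic annuli bounds the first term by $Cr^2$. The second is at most $Cr$ in absolute value.
\end{proof}

For the rest of the section we consider the following situation.
\begin{itemize}
\item[$(\ast)$] $\cN_i$ are smooth flows in $\RR^{d+1}$ with area ratios at most $\Lambda$, and $P_i\in\cN_i$ converge to $X=(x_0,t_0)$. For some $t_-<t_0$, each $\cN_i$ is defined at least on $[t_-,\ft(P_i)]$, and $\cN_i\rightharpoonup\cN$ on $(t_-,t_0)$.
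\end{itemize}
We only consider tangent flows at negative times.

\begin{proposition}\label{prop:criterion}
Assume $(\ast)$. Suppose that there are $R>0$ and subsolutions $f_i$ on $\cN_i\cap(B_{2R}(x_0)\times[t_0-R^2,\ft(P_i)])$ with
\[
0\le f_i\le\Lambda,\qquad f_i(P_i)\ge1,\qquad Z\le\Lambda(H+\Lambda)\ \text{ on }\{f_i>0\}.
\]
Then every tangent flow to $\cN$ at $X$ is a hyperplane or a shrinking cylinder, with multiplicity one.
\end{proposition}

\begin{proof}
We pass to subsequences without relabeling.

\emph{Step 1: the functions survive at small scales.} For $t\in(t_0-R^2,t_0)$ and $i$ large, set $I_i(t)=\int_{N_i(t)}f_i^2\eta^2\rho_X$. These functions are uniformly bounded, and $I_i(t)-Ct$ is nonincreasing by \eqref{eq:monotonicity}. By Helly's theorem we may assume that $I_i\to I$ pointwise. For fixed $t<t_0$ we have $\rho_{P_i}(\cdot,t)\to\rho_X(\cdot,t)$ uniformly. So the last claim of Lemma \ref{lemm:meanvalue} gives $1\le I(t)+C(t_0-t)$. Therefore
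\begin{equation}\label{eq:Ilimit}
\lim_{t\nearrow t_0}I(t)\ \text{ exists and is at least }1.
\end{equation}

Let $\cT$ be a tangent flow at $X$, obtained along scales $r_j\to0$. Let $\cN^j$ and $f^j$ denote $\cN_{i_j}$ and $f_{i_j}$, parabolically rescaled about $X$ by $1/r_j$. Choose $i_j$ so large that $\cN^j\rightharpoonup\cT$, and that $|I_{i_j}-I|\le1/j$ at the two times $t_0-2r_j^2$ and $t_0-r_j^2$. Write $\rho=\rho_{(0,0)}$. By \eqref{eq:monotonicity} and \eqref{eq:Ilimit},
\begin{gather}
\int_{N^j(t)}(f^j)^2\rho\ge\tfrac12\quad\text{for $t\in[-2,-1]$ and $j$ large},\label{eq:mass}\\
\int_{-2}^{-1}\!\!\int_{N^j(t)\cap B_{R/r_j}}|\nabla f^j|^2\rho\to0 .\label{eq:dissipation}
\end{gather}
The hypothesis on $Z$ rescales to
\begin{equation}\label{eq:rescaledZ}
Z\le\Lambda(H+\Lambda r_j)\quad\text{on }\{f^j>0\}.
\end{equation}

By \eqref{eq:mass} and the bounds on $f^j$ and on the area ratios, there are $c,R'>0$ so that
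\[
\cH^d\big(N^j(t)\cap B_{R'}\cap\{f^j\ge c\}\big)\ge2c\qquad\text{for all }t\in[-2,-1].
\]
Brakke's inequality bounds $\int_{-2}^{-1}\int_{N^j(t)\cap B_{R'+2}}H^2$ uniformly in $j$. Using \eqref{eq:dissipation}, we can thus choose $t_j\in[-2,-1]$ with
\begin{equation}\label{eq:slice}
\int_{N^j(t_j)\cap B_{R'+2}}H^2\le C,\qquad\int_{N^j(t_j)\cap B_{R/r_j}}|\nabla f^j|^2\rho\to0 .
\end{equation}
We may assume that $t_j\to t_\infty$. Set $S_j=N^j(t_j)$, and let $V$ be the shrinker $\cT(t_\infty)$. For a fixed test function, the mass of a Brakke flow is monotone in time up to a linear term. The mass of $\cT$ is continuous for $t<0$, so the masses converge uniformly in $t\in[-2,-1]$. Hence $\cH^d\lfloor S_j$ converges to the mass measure of $V$.

\emph{Step 2: $V$ has a point of density one.} Let $G_j$ be the set of $x\in S_j\cap B_{R'}$ such that
\[
f^j(x)\ge c\qquad\text{and}\qquad\int_{S_j\cap B_r(x)}H^2\le Kr^d\ \text{ for all }r\le2 .
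\]
By Vitali's covering lemma, the area ratio bound and \eqref{eq:slice}, the second condition fails on a set of measure at most $C/K$. Fix $K$ so large that $\cH^d(G_j)\ge c$. Let $p_0$ be a point in the support of the limit of the measures $\cH^d\lfloor G_j$, and choose $p_j\in G_j$ with $p_j\to p_0$.

Letting $r\to0$ in the definition of $G_j$ gives $H(p_j)^2\le K/\omega_d$. Then \eqref{eq:rescaledZ} bounds $Z(p_j)$ independently of $j$. So Lemma \ref{lemm:density} applies to $S_j$ at $p_j$, with $e=\nu(p_j)$ and with uniform constants. Passing its conclusion to the limit, we find that $V$ has density one at $p_0$.

\emph{Step 3: mean convexity propagates.} By Allard's theorem \cite[\S24]{Simon}, the points where $V$ has density one form a smooth embedded hypersurface that is relatively open in $\supp V$. Let $\Sigma$ be its connected component through $p_0$. Since $\cT$ moves by dilations, it is smooth with multiplicity one near $\Sigma\times\{t_\infty\}$. By (B2), $S_j$ converges smoothly to $\Sigma$, with one sheet, near each compact subset of $\Sigma$. Orient $\Sigma$ by the limit of the normals.

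By \eqref{eq:slice} and the Poincar\'e inequality, $f^j$ converges in $L^2_{\mathrm{loc}}(\Sigma)$ to a constant. This constant is positive, because $f^j\ge c$ on a set of definite measure near $p_0$. So every $p\in\Sigma$ is a limit of points of $S_j$ at which \eqref{eq:rescaledZ} holds. Also, every point of $\supp V$ is a limit of points of $S_j$. We conclude that
\begin{equation}\label{eq:limitballs}
2|(y-p)\cdot\nu_\Sigma(p)|\le\Lambda H_\Sigma(p)\,|y-p|^2\qquad\text{for all }p\in\Sigma,\ y\in\supp V .
\end{equation}
In particular, $H_\Sigma\ge0$.

\emph{Step 4: $\Sigma$ is all of $V$.} By (B3), the mean curvature of $V$ satisfies $|\bH|\le|x|/2$. Together with \eqref{eq:limitballs}, this shows that Lemma \ref{lemm:density} applies to $V$ at each $p\in\Sigma$, with constants that are uniform on bounded sets. Its conclusion passes to limit points of $\Sigma$. So these have density one, and they belong to $\Sigma$.

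Thus $\Sigma$ is a complete embedded shrinker that is both open and closed in $\supp V$. The rest of $V$ is then a shrinker whose support is disjoint from $\Sigma$, and it vanishes by (B4). Finally, (B5) shows that $\Sigma$ is a hyperplane or a cylinder.
\end{proof}

We can now prove the main technical result.

\begin{theorem}\label{theo:technical}
Assume $(\ast)$. Suppose that the flows $\cN_i$ carry positive Jacobi fields $w_i$ with
\[
1+Z\le Lw_i\qquad\text{and}\qquad\frac{1+|H|}{w_i}(P_i)\ge2a
\]
for constants $L,a>0$. Then every tangent flow to $\cN$ at $X$ is a hyperplane or a shrinking cylinder, with multiplicity one.
\end{theorem}

\begin{proof}
We construct the functions $f_i$ of Proposition \ref{prop:criterion}, increasing $\Lambda$ as needed. Along a subsequence, either $1/w_i(P_i)\ge a$ or $(|H|/w_i)(P_i)\ge a$.

In the first case, set $f_i=(\log(3/aw_i))_+$. This is a subsolution by Lemma \ref{lemm:subsolution}. It is uniformly bounded because $w_i\ge1/L$, and $f_i(P_i)\ge\log3>1$. On $\{f_i>0\}$ we have $Z\le3L/a$, and so $H\ge-3dL/a$. Hence $Z\le\Lambda(H+\Lambda)$ there if $\Lambda$ is large.

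In the second case, set $\psi_i=H/w_i$, so that $|\psi_i|\le dL$. After reversing the normals if necessary, we have $\psi_i(P_i)\ge a$. Let
\[
m=\lim_{r\to0}\ \limsup_{i\to\infty}\ \sup_{\cN_i\cap B_r(X)}\psi_i\ \in[a,dL].
\]
After passing to a subsequence and choosing new points $P_i\to X$, we may assume that $\psi_i(P_i)\to m$. Set $\delta=m^2/(12dL)$. There is a fixed spacetime neighborhood of $X$ on which $\psi_i\le m+\delta$ for all large $i$. On it,
\[
v_i:=(m+2\delta)w_i-H\ \ge\ \delta w_i
\]
is a positive Jacobi field. By Lemma \ref{lemm:subsolution},
\[
f_i=\Big(\log\frac{mZ}{2Lv_i}\Big)_+
\]
is a subsolution there. It is uniformly bounded because $Z/v_i\le L/\delta$. Since $Z\ge H/d$, we have
\[
\liminf_{i\to\infty}\frac{mZ}{2Lv_i}(P_i)\ge\frac{m^2}{4dL\delta}=3,
\]
so $f_i(P_i)\ge1$ for large $i$. Finally, if $\psi_i\le m/2$ at some point, then $v_i\ge mw_i/2\ge mZ/(2L)$, and $f_i$ vanishes at that point. So on $\{f_i>0\}$ we have $H>mw_i/2$, and therefore $Z\le Lw_i\le 2LH/m$.

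In both cases, Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:linear}]
By the maximum principle, $\min w$ is nondecreasing in time. Together with Corollary \ref{coro:noncollapsing}, this gives $1+Z\le Lw$ on $[0,T)$ for some $L$. Suppose that $(1+|H|)/w$ does not tend to zero at $X$. Then Theorem \ref{theo:technical} applies to the constant sequence of flows. A hyperplane of multiplicity one is not a tangent flow at a singular point \cite{White}. So $X$ is cylindrical.
\end{proof}

\section{Critical points of the level set function}\label{sec:critical}

Let $u^\eps$ be as in (L3). The graphs of $u^\eps(\cdot,t)/\eps$ form a smooth flow $\cN^\eps$ in $\RR^{n+2}$. Its upward normal and mean curvature are
\begin{equation}\label{eq:graph}
\nu=w^\eps\,(-Du^\eps,\eps),\qquad H=w^\eps u^\eps_t,\qquad\text{where }w^\eps=(\eps^2+|Du^\eps|^2)^{-1/2}.
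\end{equation}
In particular, $w^\eps=\eps^{-1}\nu\cdot e_{n+2}$ is a positive Jacobi field.

\begin{lemma}\label{lemm:regularized}
There are constants $\Lambda,L$, independent of $\eps$, so that $\cN^\eps$ has area ratios at most $\Lambda$ and $1+Z\le Lw^\eps$.
\end{lemma}

\begin{proof}
The initial graph consists of two horizontal pieces and the image of $M\times\gamma_\eps$ under a fixed bi-Lipschitz map. Here $\gamma_\eps\subset\RR^2$ is the graph of the monotone function $\theta/\eps$. This curve has length at most $4r$ in any disk of radius $r$, and $M$ has bounded area ratios. So the area ratios are bounded initially, and hence at all times.

Let $\hat x,\hat y$ be the points of the graph over $x,y$ at a fixed time. Then
\[
(\hat y-\hat x)\cdot\nu(\hat x)=w^\eps(x)\big(u^\eps(y)-u^\eps(x)-Du^\eps(x)\cdot(y-x)\big).
\]
By Taylor's theorem, $Z\le w^\eps\sup|D^2u^\eps(\cdot,t)|$. So $Z/w^\eps$ is bounded on bounded time intervals, and Corollary \ref{coro:noncollapsing} gives $Z\le w^\eps\sup|D^2u_0|$. Finally, $1/w^\eps\le1+\sup|Du_0|$.
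\end{proof}

By \eqref{eq:graph}, we have
\begin{equation}\label{eq:du}
|Du^\eps|+|u^\eps_t|\le\frac{1+|H|}{w^\eps}\le(n+1)L .
\end{equation}
In particular, $u$ is Lipschitz on spacetime.

\begin{proof}[Proof of Theorem \ref{theo:critical}]
Let $X=(x_0,t_0)\in\{u=s\}$ with $t_0>0$, and suppose that $\lip u(X)>0$. We will show that $X$ is regular or cylindrical.

Since $u^\eps\to u$ locally uniformly, there are $\eps_i\to0$ and $X_i=(x_i,t_i)\to X$ so that $|Du^{\eps_i}|+|u^{\eps_i}_t|$ is bounded below at $X_i$ by a positive constant. Set $s_i=u^{\eps_i}(X_i)$, so that $s_i\to s$. Let $\cN_i$ be the flow of graphs of $(u^{\eps_i}-s_i)/\eps_i$, which is a vertical translate of $\cN^{\eps_i}$. It contains $P_i=((x_i,0),t_i)$, and $P_i\to\hat X:=((x_0,0),t_0)$.

By (B1) we may assume that $\cN_i\rightharpoonup\cN$. By Lemma \ref{lemm:regularized} and \eqref{eq:du}, Theorem \ref{theo:technical} applies. So every tangent flow to $\cN$ at $\hat X$ is a hyperplane or a cylinder, with multiplicity one. It remains to pass from $\cN$ to $\{u=s\}$.

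\smallskip
\noindent\emph{Claim.} Let $O\subset\RR^{n+1}\times(0,\infty)$ be open. Suppose that $\cN$ is smooth with multiplicity one in $\{(x,t)\in O,\ |x_{n+2}|<b\}$ for some $b>0$. Then $\nu\cdot e_{n+2}=0$ there, and $\{u=s\}\cap O$ equals the smooth mean curvature flow
\[
\Gamma=\{(x,t)\in O:((x,0),t)\in\supp\cN\}.
\]

To prove this, note that $u^{\eps_i}=s_i+\eps_ix_{n+2}$ on $\cN_i$. So $\supp\cN$ projects into $\{u=s\}$. If $\nu\cdot e_{n+2}\ne0$ at a smooth point, then $u\equiv s$ on an open subset of spacetime, and $s$ is exceptional. Hence $\cN$ is locally a product with the vertical line in the given region. It follows that $\Gamma$ is a smooth mean curvature flow contained in $\{u=s\}$.

Conversely, let $Y\in O\setminus\Gamma$. The supports converge, so $u^{\eps_i}\ne s_i$ on a fixed ball about $Y$ for all large $i$. In the limit, either $u\ge s$ or $u\le s$ on that ball. As $s$ is not exceptional, $u(Y)\ne s$. This proves the claim.

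\smallskip
If some tangent flow at $\hat X$ is a hyperplane, then $\cN$ is smooth with multiplicity one near $\hat X$, by unit-regularity. The claim shows that $X$ is regular.

Otherwise, by (B2), every sequence of blow-ups of $\cN$ at $\hat X$ subconverges smoothly on compact subsets of $\{t<0\}$ to a shrinking cylinder in $\RR^{n+2}$. By the claim, this cylinder is a product with the vertical line, and the blow-ups of $\{u=s\}$ converge smoothly to its horizontal cross-section. So $X$ is a cylindrical singular point.
\end{proof}

\section{Lipschitz stable flows}\label{sec:stable}

In this section we prove Theorem \ref{theo:stable}. Let $\{M_s\}$ be a foliation by hypersurfaces parallel to $M=M_0$, with $s$ proportional to the signed distance. Write $\cM=\{u=0\}$.

\begin{proof}[Proof that \textup{(b)} implies \textup{(a)}]
By \eqref{eq:stable}, every $X\in\cM$ lies within distance $Ch$ of both $\{u=h\}$ and $\{u=-h\}$, for all small $h>0$. So $0$ is not exceptional, and $\lip u(X)\ge1/C$. By Theorem \ref{theo:critical}, every point of $\cM\cap\{t>0\}$ is regular or cylindrical.

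No such point is a Lebesgue density point of $\cM$ for parabolic balls. Hence $\cM$ has measure zero, i.e., it does not fatten. By \cite[11.4]{IlmanenElliptic} (cf.\ \cite[Section 7]{CCMS}),
\[
t\mapsto\cH^n\lfloor\partial^*\{u(\cdot,t)<0\}
\]
is a unit-regular cyclic integral Brakke flow that starts at $M$ and is supported in $\cM$. Wherever $\cM$ is smooth, $u$ changes sign across it, because $0$ is not exceptional. So the Brakke flow agrees with $\cM$, with multiplicity one, on the smooth part of $\cM$. Its singular points are therefore cylindrical.
\end{proof}

For the converse we use the following known result. See also \cite[Sections 1 and 2]{DHS}.

\begin{theorem}[Bamler--Lai \cite{BL}, Hershkovits--White \cite{HW}]\label{theo:BL}
Assume \textup{(a)}. Then the support of the Brakke flow is $\cM$, and it is the common boundary of $\{u<0\}$ and $\{u>0\}$. Each singular point has a spacetime neighborhood in which one of the sets $\{u\ge0\}$, $\{u\le0\}$ grows with time and the other shrinks. In this neighborhood, $H\ne0$ at regular points.
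\end{theorem}

\begin{proof}[Proof that \textup{(a)} implies \textup{(b)}]
We build barriers by shifting $\cM$ in time near its singular set, and in the normal direction elsewhere.

On the regular part, let $\nu$ be the unit normal that points into $\{u>0\}$. By Theorem \ref{theo:BL} and a partition of unity, there is a smooth compactly supported vector field $\xi=(\xi_x,\xi_t)$ on $\RR^{n+1}\times[0,\infty)$, with $\xi_t=0$ near $t=0$, such that:
\begin{itemize}
\item near each singular point, $\xi=\partial_t$ if $\{u\ge0\}$ grows there, and $\xi=-\partial_t$ if it shrinks;
\item $g:=\xi_x\cdot\nu-\xi_tH>0$ on the regular part of $\cM$.
\end{itemize}
Set $\Phi_h(X)=X+he^{\beta\ft(X)}\xi(X)$, which is a diffeomorphism for $|h|$ small. We claim that $E_h=\Phi_h(\{u\ge0\})$ is a set subsolution if $\beta$ is large and $h>0$ is then chosen small.

Near a singular point, $\Phi_h(x,t)=(x,\sigma(t))$ with $\sigma(t)=t\pm he^{\beta t}$. Suppose that a test function $\zeta$ touches the indicator of $E_h$ from above at a point of $E_h$ in this region. Then $\zeta\circ\Phi_h$ touches the indicator of $\{u\ge0\}$. So the subsolution inequality holds with $\sigma'\zeta_t$ in place of $\zeta_t$. If the set grows, then $\zeta_t\ge0$ and $\sigma'>1$. If it shrinks, then $\zeta_t\le0$ and $0<\sigma'<1$. In both cases $\zeta_t\le\sigma'\zeta_t$, which gives the required inequality.

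The rest of $\cM$ is a compact subset of the regular part. Over it, the slices of $\Phi_h(\cM)$ are normal graphs of $he^{\beta t}g+O(h^2)$, with the error controlled in $C^2$. Their normal speed exceeds their mean curvature by
\[
he^{\beta t}\big(\beta g+\Box g-|A|^2g\big)+O(h^2).
\]
This is positive for $\beta$ large and $h$ small. So $E_h$ recedes faster than mean curvature flow there, and the claim follows.

The initial slice of $E_h$ lies in $\{u_0\ge ch\}$ for some $c>0$. By (L2), and the same argument on the other side,
\begin{equation}\label{eq:barrier}
u\ge ch\ \text{ on }\Phi_h(\{u\ge0\}),\qquad u\le-ch\ \text{ on }\Phi_{-h}(\{u\le0\}).
\end{equation}

Now let $M'=\Graph_M\varphi$, and choose $h\le C\sup|\varphi|$ so that $M'\subset\{|u_0|\le ch/2\}$. Let $u'$ be a solution of the level set equation whose initial data vanish exactly on $M'$ and are negative inside and positive outside. By comparison, $u'>0$ on $\{u\ge ch\}$ and $u'<0$ on $\{u\le-ch\}$.

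If $X\in\cM$, then \eqref{eq:barrier} shows that $u'$ has opposite signs at $\Phi_{h}(X)$ and $\Phi_{-h}(X)$. So $X$ is within $Ch$ of $\cM(M')$. If $Y\in\cM(M')$, then $|u(Y)|<ch$, and \eqref{eq:barrier} gives $u(\Phi_h^{-1}(Y))<0<u(\Phi_{-h}^{-1}(Y))$. So $Y$ is within $Ch$ of $\cM$. This proves \eqref{eq:stable}.
\end{proof}

\section{Generic mean curvature flow in all dimensions}\label{sec:generic}

Let $Q\subset\RR^{n+1}$ be closed. We say that $\cM(M_s)$ \emph{touches} $Q$ at $(x,t)$ if $x\in Q$, $u(x,t)=s$, and $u(\cdot,t)-s$ is either nonnegative or nonpositive on a neighborhood of $x$ in $Q$. Both genericity results are cases of the following one.

\begin{theorem}\label{theo:contact}
Fix a foliation $\{M_s\}$ and a closed set $Q\subset\RR^{n+1}$. For almost every $s$, each point with $t>0$ at which $\cM(M_s)$ touches $Q$ is regular or cylindrical.
\end{theorem}

\begin{proof}
For each closed rational ball $B$ that meets $Q$, consider the Lipschitz functions
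\[
t\mapsto\min_{Q\cap B}u(\cdot,t),\qquad t\mapsto\max_{Q\cap B}u(\cdot,t).
\]
A Lipschitz function of one variable maps the set where its derivative vanishes or fails to exist to a null set. Discard these countably many null sets, together with the exceptional values.

Let $s$ be a remaining value. Suppose that $\cM(M_s)$ touches $Q$ at a point $X=(x,t)$, $t>0$, that is neither regular nor cylindrical. Say $u(\cdot,t)\ge s$ on $Q\cap B$, where $B$ is a closed rational ball containing $x$; the other case is symmetric. Let $q=\min_{Q\cap B}u$, so that $q(t)=s$. By Theorem \ref{theo:critical},
\[
q(t')\le u(x,t')=q(t)+o(|t'-t|)\qquad\text{as }t'\to t .
\]
So $q'(t)$ vanishes or fails to exist. This contradicts the choice of $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:extinction}]
Let $s$ be as in Theorem \ref{theo:contact} with $Q=\RR^{n+1}$, and let $T$ be the extinction time of $\cM(M_s)$. Note that $u>s$ outside a large ball. If $u(\cdot,T)<s$ somewhere, then $u$ would take the value $s$ at slightly later times. So $u(\cdot,T)\ge s$, and $\cM(M_s)$ touches $Q$ at each of its points at time $T$. None of these points is regular, since the flow is empty after time $T$. Hence they are all cylindrical.
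\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:tubes}]
Let $s$ be as in Theorem \ref{theo:contact} with $Q=\{z=0\}$. Let $M(t)$, $t\in[0,T)$, be the maximal smooth flow of $M_s$. It is periodic and invariant under the reflections. Comparison with the shrinking cylinders $\{|z|=r(t)\}$ shows that $T<\infty$. Write $\nu_i=\nu\cdot\partial_{z_i}$. By symmetry, $\nu_i=0$ on $\{z_i=0\}$.

We first show that all singular points at time $T$ lie in $Q$. On $\{z_i\ge0\}$, which meets the flow in a compact set modulo $\ZZ^k$, the maximum principle gives $\nu_i\ge0$. Then $\Box(\nu_i-cz_i)=|A|^2\nu_i\ge0$, so the inequality $\nu_i\ge cz_i$ persists on $\{z_i\geq 0\}$ for all $t<T$. Thus, near any point with $z\ne0$, some component of $\nu$ is bounded away from zero, uniformly in $t<T$. By the interior curvature estimate of Ecker--Huisken \cite[Theorem 3.1]{EH}, the curvature stays bounded near that point as $t\nearrow T$.

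Next, $M(t)$ is disjoint from $Q$ for $t<T$. Indeed, at a first point of contact, the normal would be orthogonal to $Q$. But it would also have $\nu_i=0$ for every $i$, which is impossible.

By (L1), $u-s$ therefore has a fixed sign on $Q\times[0,T)$. So $\cM(M_s)$ touches $Q$ at every singular point at time $T$. By Theorem \ref{theo:contact}, these points are cylindrical.
\end{proof}

\appendix

\section{The two-point inequality}\label{app:twopoint}

The inequality below is due to Brendle \cite{Brendle}, who refined \cite{Andrews,ALM}; see also \cite{BN}. We include a proof because we need it for the two-sided quantity $Z$, without mean convexity, and also at points where $Z$ equals a principal curvature.

\begin{lemma}\label{lemm:twopoint}
On a smooth flow, suppose that a smooth function $\phi$ satisfies $\phi\ge Z$ near $(x_0,t_0)$, and $\phi=Z>0$ at $(x_0,t_0)$. Then at that point
\[
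\Box\phi\le|A|^2\phi-\frac{|\nabla\phi|^2}{\phi},\qquad\text{or equivalently,}\qquad\Box\log\phi\le|A|^2 .
\]
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_d$ be an orthonormal principal frame at $x_0$, with principal curvatures $\kappa_i$. Then $0\le\phi-\kappa_i\le2\phi$. The supremum defining $Z$ is either attained at some $y_0\ne x_0$, or approached as $y\to x_0$. After reversing $\nu$ if necessary, we may drop the absolute value at the maximum.

\emph{Case 1: the supremum is attained at $y_0\ne x_0$.} Write $\ell=y-x$ and $\nu=\nu(x,t)$. The function
\[
P(x,y,t)=\tfrac12\phi(x,t)|\ell|^2-\ell\cdot\nu
\]
has a local minimum, equal to zero, at $(x_0,y_0,t_0)$. We compute at this point.

Since $P=0$, the vector $\nu'=\nu-\phi\ell$ is the reflection of $\nu$ in $\ell^\perp$. Since $\nabla_yP=0$, it is a unit normal at $y_0$. Set $H'=\bH(y_0)\cdot\nu'$. The reflected vectors $e_i'=e_i-2|\ell|^{-2}(\ell\cdot e_i)\ell$ form an orthonormal tangent frame at $y_0$. Use normal coordinates for these two frames. The condition $\partial_{x_i}P=0$ reads
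\begin{equation}\label{eq:firstorder}
\tfrac12\phi_i|\ell|^2=(\phi-\kappa_i)\,\ell\cdot e_i .
\end{equation}
Using the Codazzi equations and $\partial_t\nu=-\nabla H$, we find
\begin{align*}
\sum_i\partial_{x_i}^2P&=\tfrac12|\ell|^2\Delta\phi-2\ell\cdot\nabla\phi+d\phi-H+\ell\cdot\nabla H+(|A|^2-\phi H)\,\ell\cdot\nu,\\
\sum_i\partial_{y_i}^2P&=d\phi-H',\\
\partial_{x_i}\partial_{y_i}P&=\phi_i\,\ell\cdot e_i'-(\phi-\kappa_i)\,e_i\cdot e_i'=-(\phi-\kappa_i),\\
\partial_tP&=\tfrac12|\ell|^2\partial_t\phi+H-H'+\ell\cdot\nabla H-\phi H\,\ell\cdot\nu .
\end{align*}
Here $d\phi$ is the product of $d$ and $\phi$, and the third line uses \eqref{eq:firstorder}. Since $\ell\cdot\nu=\frac12\phi|\ell|^2$, we obtain
\[
0\ge\partial_tP-\sum_i(\partial_{x_i}+\partial_{y_i})^2P=\tfrac12|\ell|^2\big(\Box\phi-|A|^2\phi\big)+2\ell\cdot\nabla\phi .
\]
By \eqref{eq:firstorder} and $0\le\phi-\kappa_i\le2\phi$, we have $\phi_i\,\ell\cdot e_i\ge|\ell|^2\phi_i^2/(4\phi)$ for each $i$. The asserted inequality follows.

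\emph{Case 2: $Z=\kappa_1$ at $(x_0,t_0)$.} Let $S$ be the shape operator, which satisfies $\Box S=|A|^2S$. For any tangent vector field $\xi$ with $\xi=e_1$ at $(x_0,t_0)$, the function
\[
F=\big((S-\phi)\xi\big)\cdot\xi
\]
has a local maximum, equal to zero, at that point. In particular, $\nabla_i\phi=\nabla_iA_{11}$.

Along the geodesic $\gamma$ from $x_0$ in the direction $e_1$, we have
\[
\frac{2(\gamma(\sigma)-x_0)\cdot\nu}{|\gamma(\sigma)-x_0|^2}=\kappa_1+\tfrac13\sigma\,\nabla_1A_{11}+O(\sigma^2).
\]
This is at most $\kappa_1$ for both signs of $\sigma$. So $\nabla_1\phi=\nabla_1A_{11}=0$, and $b=\nabla\phi/(2\phi)$ is orthogonal to $e_1$.

Choose $\xi$ so that, at the point, $\nabla_{e_1}\xi=b$ and $\nabla_{e_i}\xi=0$ for $i>1$. By the Codazzi equations, $(\nabla_{e_1}A)(e_1,b)=b\cdot\nabla\phi$. Since $(S-\phi)e_1=0$ and $S-\phi\ge-2\phi$, we get
\begin{align*}
0\le\Box F&=|A|^2\phi-\Box\phi-4\,b\cdot\nabla\phi-2\big((S-\phi)b\big)\cdot b\\
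&\le|A|^2\phi-\Box\phi-4\,b\cdot\nabla\phi+4\phi|b|^2
=|A|^2\phi-\Box\phi-\frac{|\nabla\phi|^2}{\phi}.\qedhere
\end{align*}
\end{proof}

\begin{thebibliography}{CCMS24}

\bibitem[And12]{Andrews} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. \textbf{16} (2012).

\bibitem[ALM13]{ALM} B. Andrews, M. Langford, and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{30} (2013).

\bibitem[BK23]{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem[BL25]{BL} R. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the mean convex neighborhood conjecture}, arXiv:2512.24524.

\bibitem[Bre15]{Brendle} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. \textbf{202} (2015).

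\bibitem[BN24]{BN} S. Brendle and K. Naff, \emph{A local noncollapsing estimate for mean curvature flow}, Amer. J. Math. \textbf{146} (2024).

\bibitem[CGG91]{CGG} Y.-G. Chen, Y. Giga, and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. \textbf{33} (1991).

\bibitem[CCMS24]{CCMS} O. Chodosh, K. Choi, C. Mantoulidis, and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. \textbf{237} (2024).

\bibitem[CCS23]{CCS} O. Chodosh, K. Choi, and F. Schulze, \emph{Mean curvature flow with generic initial data II}, arXiv:2302.08409.

\bibitem[CMS25]{CMS} O. Chodosh, C. Mantoulidis, and F. Schulze, \emph{Mean curvature flow with generic low-entropy initial data II}, Duke Math. J. \textbf{174} (2025).

\bibitem[CM12]{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. (2) \textbf{175} (2012).

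\bibitem[DHS26]{DHS} J. M. Daniels-Holgate, O. Hershkovits, and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem[EH91]{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. \textbf{105} (1991).

\bibitem[ES91]{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. \textbf{33} (1991).

\bibitem[Gig06]{Giga} Y. Giga, \emph{Surface evolution equations: a level set approach}, Birkh\"auser, 2006.

\bibitem[HK17]{HK} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. \textbf{70} (2017).

\bibitem[HW20]{HW} O. Hershkovits and B. White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem[Hui90]{Huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990).

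\bibitem[Ilm94]{IlmanenElliptic} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. \textbf{108} (1994).

\bibitem[Ilm03]{IlmanenProblems} T. Ilmanen, \emph{Problems in mean curvature flow}, preprint, 2003.

\bibitem[Sim83]{Simon} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. \textbf{3}, 1983.

\bibitem[Sz\'e26]{Szekelyhidi} G. Sz\'ekelyhidi, \emph{Nondegenerate neck pinches along the mean curvature flow}, arXiv:2603.11022.

\bibitem[Vel94]{Velazquez} J. J. L. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{21} (1994).

\bibitem[Whi05]{White} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. (2) \textbf{161} (2005).

\end{thebibliography}

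\end{document}
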